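\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbf E}
\newcommand{\R}{\mathbf R}
\newcommand{\T}{\mathbf T}
\newcommand{\Z}{\mathbf Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\cB}{\mathcal B}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\newcommand{\XX}{\mathbb X}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\wh}{\widehat}
\newcommand{\ov}{\overline}

\begin{document}

\title[White noise from deterministic waves]{White noise from deterministic waves:\\ weak universality out of equilibrium}
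\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a deterministic, weakly nonlinear wave equation on a large two-dimensional torus. For thermal initial data, Sun, Tzvetkov and Xu showed that its macroscopic limit is the renormalised cubic wave equation. We prove that for Gaussian data with an arbitrary smooth spectrum supported away from the origin, the limit is the renormalised \emph{stochastic} cubic wave equation driven by space-time white noise. The noise is created by resonances among the short waves, and its strength is an explicit sum over all Hermite components of the nonlinearity of order at least five. The result holds for dispersion exponents close to $1$, independently of the degree of the potential. Near a tricritical point it yields the equation of Gubinelli--Koch--Oh, globally in time. We also prove a version for an autonomous Hamiltonian system.
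\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{From microscopic waves to macroscopic noise}

This article concerns the long waves that are generated by short ones in the equation
\begin{equation}\label{eq:micro}
\partial_t^2\tilde u+\omega(|\nabla|)^2\tilde u+N^{-\theta}\widetilde\Pi_NV_N'(\tilde u)=\tilde m\,\tilde u,
\qquad x\in\T_N^2=(\R/2\pi N\Z)^2 .
\end{equation}
Here $\widetilde\Pi_N$ keeps the wave vectors $k/N$ with $|k|\le N$, $V_N$ is an even polynomial, and $\tilde m$ is a small mass that does not depend on $x$. The only randomness is in the initial data
\begin{equation}\label{eq:data}
(\tilde u,\partial_t\tilde u)|_{t=0}=\frac1{2\pi N}\sum_{k\in\Z^2}\rho(k/N)\big(g_k,\;\omega_N(|k|/N)\,g_k'\big)e^{ik\cdot x/N},
\end{equation}
where $\omega_N=(\omega^2+N^{-2\alpha})^{1/2}$, and $g_k,g_k'$ are standard complex Gaussians, independent apart from the conditions that make the data real.

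For $\omega(r)=r^\alpha$ and $\tilde m=0$ this is the model of Sun, Tzvetkov and Xu \cite{STX}. They take the thermal profile $\rho=1/\omega_N$ and prove, for $\alpha\in(\frac89,1)$, that the macroscopic limit is the deterministic Wick-ordered cubic wave equation. They remark that the thermal profile is a restrictive choice. We show that other profiles lead to another universality class, in which the limit is a stochastic PDE.

\begin{assumption}\label{as:omega}
We have $\omega(r)=r^\alpha\ell(r^2)$ with $\alpha\le1$, $\ell$ smooth and $\ell(0)=1$, and $\omega'>0>\omega''$ on $(0,\infty)$. The profile $\rho\not\equiv0$ is real, even, smooth and compactly supported in $\{0<|\zeta|<1\}$.
\end{assumption}

Examples are $\omega(r)=r^\alpha$ with $\alpha<1$, and $\omega(r)=r/\sqrt{1+r^2}$ with $\alpha=1$. In infinite volume, the free evolution of \eqref{eq:data} has covariance and variance
\[
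C(t,x)=\frac1{4\pi^2}\int_{\R^2}\rho(\zeta)^2\cos\big(t\omega(|\zeta|)\big)e^{i\zeta\cdot x}\,d\zeta,\qquad \sigma^2=C(0,0).
\]
Let $H_n(\cdot\,;\sigma^2)$ be the monic Hermite polynomials with variance $\sigma^2$.

\begin{assumption}\label{as:V}
For some $\lambda\in\R$ and $\kappa\ge0$,
\[
V_N'=\lambda N^{-\kappa}H_3(\cdot\,;\sigma^2)+\sum_{n\ge5\ \mathrm{odd}}\lambda_nH_n(\cdot\,;\sigma^2),
\]
where the sum is finite and non-empty, with positive leading coefficient.
\end{assumption}

The absence of $H_1$ is the bifurcation condition of \cite{STX}. For $\kappa=0$ the potential is a fixed polynomial. For $\kappa>0$ it approaches a tricritical point. The strength $\Gamma\ge0$ of the limiting noise is given by
\begin{equation}\label{eq:Gamma}
\Gamma^2=\sum_{n\ge5}n!\,\lambda_n^2\int_{\R\times\R^2}C(t,x)^n\,dt\,dx .
\end{equation}
These integrals converge absolutely, because $|C|\lesssim\jb t^{-1}$ and $\|C(t)\|_{L^2}\lesssim1$.

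\begin{example}
Suppose that $\rho$ has no zero on two circles with radii $r_1,r_2$ such that $3\omega(r_1)=2\omega(r_2)$. Then $\Gamma>0$. Indeed, $\int C^n$ is a positive multiple of the value at $0$ of the continuous density of $\big(\sum\pm\omega(|\zeta_i|),\sum\zeta_i\big)$ under $\prod\rho(\zeta_i)^2d\zeta_i$, summed over the signs. Take three vectors of length $r_1$ at angles $2\pi/3$, with sign $+$, and two opposite vectors of length $r_2$, with sign $-$. If $n>5$, add pairs of opposite vectors with opposite signs. At this configuration the map vanishes and is a submersion, so the density is positive at $0$.
\end{example}

\subsection{The macroscopic model}

Put
\[
\beta=1-\alpha,\qquad \eta=\beta+\kappa,\qquad \theta=\frac{5\alpha-2-\kappa}3,\qquad A=N^{-\frac12+\frac\beta6+\frac\kappa3},
\]
and $u_N(t,x)=A^{-1}\tilde u(N^\alpha t,Nx)$ for $x\in\T^2=(\R/2\pi\Z)^2$. Write $\tilde m(N^\alpha t)=N^{-2\alpha}(m(t)-1)$. Then
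\begin{equation}\label{eq:macro}
\cL u_N+N^{1+\frac\alpha2}\,\Pi_NV_N'(Au_N)=m\,u_N,\qquad \cL=\partial_t^2+\Lambda^2,
\end{equation}
where $\Lambda$ has symbol $\Lambda_k=N^\alpha\omega_N(|k|/N)$ and $\Pi_K$ is the projection onto $|k|\le K$. This finite-dimensional system has global solutions, by the energy estimate.

The limiting equation is
\begin{equation}\label{eq:SNLW}
\cL_\infty u+\lambda u^{\diamond3}=\Gamma\xi,\qquad (u,\partial_tu)|_{t=0}=0,\qquad \cL_\infty=\partial_t^2+1+|\nabla|^{2\alpha},
\end{equation}
where $\xi$ is space-time white noise on $\R\times\T^2$. It is understood as in \cite{GKO}. Let $\Psi$ solve $\cL_\infty\Psi=\Gamma\xi$ with zero data, and let $\Psi^{\diamond j}$ be its Wick powers. Then $u=\Psi+v_\infty$, where
\begin{equation}\label{eq:vinfty}
\cL_\infty v_\infty+\lambda\big(\Psi^{\diamond3}+3\Psi^{\diamond2}v_\infty+3\Psi v_\infty^2+v_\infty^3\big)=0 .
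\end{equation}
For small $\eta>0$, the estimates \eqref{eq:product} below give a unique maximal solution $v_\infty\in C([0,T_*);H^{\frac12+\eta})$ with zero data, and $T_*>0$ almost surely.

\subsection{Wave dynamics}

Our main result is the following.

\begin{thm}\label{thm:main}
There are absolute constants $\eta_0,C>0$ with the following property. Let Assumptions \ref{as:omega} and \ref{as:V} hold, with $0<\eta<\eta_0$. Then there are deterministic functions $m_N(t)$, with $\sup_{[0,T]}|m_N|\lesssim_TN^{C\eta}$, such that the solutions $u_N$ of \eqref{eq:macro} with $m=m_N$ converge in law to the solution $u$ of \eqref{eq:SNLW}. More precisely, all $u_N$ and $u$ can be realised on one probability space so that
\[
\lim_{N\to\infty}\mathbf P\big(T<T_*,\ \|u_N-u\|_{C([0,T];H^{-1}(\T^2))}>\delta\big)=0\qquad\text{for all }T,\delta>0 .
\]
\end{thm}

The choice $\kappa=0$, $\omega(r)=r^\alpha$ is the equation of \cite{STX}, with a fixed potential of arbitrary degree. For $\alpha=1$ and small $\kappa>0$, the limit is the stochastic wave equation of \cite{GKO}. If moreover $\lambda>0$, the remainder $v_\infty$ exists for all times almost surely, by the main theorem of \cite{GKOT} (the size of the positive coupling constant plays no role there). In that case the convergence is global in time.

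The function $m_N$ is given explicitly in \eqref{eq:mN}. It depends on time, as does the mass in the universality theorem of \cite{GKO}, because the Wick constant of $\Psi$ does. This dependence can be traded for a mean-field term in the Hamiltonian. A bar denotes the spatial average.

\begin{thm}\label{thm:auto}
Under the same assumptions there are constants $\tilde\mu_N$ such that the following holds. Take in \eqref{eq:micro}
\[
\tilde m=\tilde\mu_N+3\lambda N^{-\theta-\kappa}\big(\ov{\tilde u^2}-\sigma^2\big),
\]
so that \eqref{eq:micro} is an autonomous, time-reversible Hamiltonian system. Then $u_N$ converges, in the sense of Theorem \ref{thm:main}, to the maximal solution of
\begin{equation}\label{eq:SNLW2}
\cL_\infty u+\lambda\big(u^{\diamond3}-3\,\ov{u^{\diamond2}}\,u\big)=\Gamma\xi,\qquad(u,\partial_tu)|_{t=0}=0 .
\end{equation}
\end{thm}

\begin{rmk}
We do not compute $\eta_0$, and the proof gives a small value. What matters is that it does not depend on the degree of $V_N$. The following comments are heuristic. For $\kappa=0$, the time $N^\alpha$ stays below the kinetic time $N^{2\theta}$ as long as $\alpha>\frac47$. This is why there is no friction in \eqref{eq:SNLW}, and it suggests the natural range of the result. At the excluded point $\eta=0$, the fluctuations of the energy density of the short waves should survive in the limit as an additional random potential.
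\end{rmk}

\subsection{Convergence of the noise}

Let $z$ be the free evolution of the data in macroscopic coordinates:
\[
z(t,x)=\frac1{2\pi N}\sum_k\rho(k/N)\big(g_k\cos t\Lambda_k+g_k'\sin t\Lambda_k\big)e^{ik\cdot x},\qquad Z=z/A .
\]
If $u_N=Z+w$, the nonlinearity in \eqref{eq:macro} is $-\xi_N+Pw+Qw^2+Fw^3+\cdots$, where
\begin{equation}\label{eq:PQF}
\begin{aligned}
\xi_N&=-N^{1+\frac\alpha2}V_N'(z),& P&=N^\kappa A^{-2}V_N''(z),\\
Q&=\tfrac12N^\kappa A^{-1}V_N'''(z),& F&=\tfrac16N^\kappa V_N''''(z).
\end{aligned}
\end{equation}
Up to factors $N^{O(\eta)}$, these fields have sizes $N^{3/2}$, $N$, $N^{1/2}$ and $1$. The first three are centred, and $\E F=\lambda$. Let $\cI=\cL^{-1}\Pi_N$, with zero data, and set
\[
X=\cI\xi_N,\qquad \XX_1=FX,\qquad\XX_2=FX^2-\E[FX^2],\qquad\XX_3=FX^3-3\E[FX^2]X .
\]

\begin{prop}\label{pr:noise}
Under the assumptions of Theorem \ref{thm:main}, for every $T$,
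\[
(X,\ X^2-\E X^2,\ \XX_1,\XX_2,\XX_3)\longrightarrow(\Psi,\ \Psi^{\diamond2},\ \lambda\Psi,\lambda\Psi^{\diamond2},\lambda\Psi^{\diamond3})
\]
in law in $C([0,T];H^{-1/4})\times L^2([0,T];W^{-1/10,\infty})^4$.
\end{prop}

The main difficulty is to pass from this statement to the solution. The time $N^\alpha$ exceeds the inverse coupling $N^\theta$ by a power of $N$, and there is no invariant measure to supply a priori bounds. Moreover, $\cI P$ is not a small operator, for two reasons. It sends long waves to short ones and back. It also contains a term through which a slow modulation of the short waves changes their frequency. We show that both parts factor through a few low Fourier modes of products with $P$, $Q$ and $Z$. We then compute every round trip from these modes to high frequencies and back. Each one is either negligible or a mass term.

\subsection{Comparison with other derivations of singular equations}

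Weak universality goes back to Hairer--Quastel \cite{HQ}; see \cite{HX} for $\Phi^4_3$. For wave equations it was proved in \cite{GKO,GKO2} with microscopic noise, in \cite{STX} with thermal data, and in \cite{LTW,Liu} for damped and forced fractional equations in three dimensions. In these works the limit contains a noise only if the microscopic equation does. Langevin forces are classically derived from harmonic baths \cite{FKM}. In \eqref{eq:micro} there is no separate bath: the noise and the nonlinearity of the limit come from the same local interaction of a single field.

Closest in mechanism are the results beyond variance blowup of Hairer \cite{Hai} and of Li, Li, Oh and Tzvetkov \cite{LLOT}, continued for the quadratic wave equation in \cite{LLLOT}. There, too, a nonlinear function of a Gaussian field becomes a new Gaussian forcing. In \cite{Hai} the original equation is already stochastic, and in \cite{LLOT} the new forcing does not depend on time. The derivation of the wave kinetic equation in \cite{DH} reaches longer times than ours, and its limit is a deterministic equation for the spectrum. We know of no earlier derivation of a nonlinear singular SPDE with space-time white noise from a deterministic nonlinear wave equation.

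Several tools are borrowed. The random tensor estimate is due to Deng, Nahmod and Yue \cite{DNY}. The use of the Gaussian Poincar\'e inequality to bound stochastic objects follows \cite{LOTT}, and the central limit argument follows \cite{NP}. The description of the high frequencies is in the spirit of the paracontrolled ansatz of \cite{GKO2,Bri}. The cancellation in Lemma \ref{lem:K}(i) is analogous to that of the irregular chains in \cite{DH}.

\subsection{Notation and conventions}

We fix $T$ and work on $[0,T]$. Constants in $\lesssim$ may depend on $T$ and on the model, but not on $N$. We write $U\preceq B$ if there is an \emph{absolute} constant $C$ such that
\[
\|U\|_{L^p(\Omega)}\lesssim_pN^{C\eta}B\qquad\text{for all }p<\infty,
\]
uniformly in all times, frequencies and cutoffs involved. Since $\eta>0$, this absorbs powers of $\log N$. If an inequality involves arbitrary functions, $\preceq$ refers to its best constant, so the functions may be random. A quantity is \emph{negligible} if it is $\preceq N^{-c}$ with an absolute $c>0$. Only finitely many such $C$ and $c$ occur, and $\eta_0$ is chosen so that negligible quantities tend to $0$. We reserve the parameters
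\[
s=\tfrac12+\eta,\qquad b=\tfrac12+\eta^2,\qquad M=N^{1/20}.
\]
We write $\Pi^\perp=\Pi_N-\Pi_M$, $\cI^\perp=\cI\Pi^\perp$, $U_{\le K}=\Pi_KU$, $U_{>K}=U-U_{\le K}$ and $U^\circ=U-\E U$. Plane waves are $e_k=e^{ik\cdot x}$ and $e_{\tau,k}=e^{i\tau t}e_k$, and $\wh U(t,k)$ is a spatial Fourier coefficient. The bilinear pairing on $[0,T]\times\T^2$ is $\jb{\cdot,\cdot}$.

Poisson summation gives $\E z^2=\sigma^2+O(N^{-\infty})$. Re-expanding $V_N'$ with the variance $\E z^2$ changes its coefficients by $O(N^{-\infty})$ and creates a linear term of that size, which we move into the mass. This affects none of the arguments, so we write as if $\E z^2=\sigma^2$, and we abbreviate $H_n=H_n(z;\sigma^2)$. The fields $Z,Q,X$ are odd in $z$, while $P,F$ are even. All have laws invariant under spatial translations.

\subsection{Organisation of the article}

Section \ref{sec:prelim} collects analytic, Gaussian and counting estimates. In Section \ref{sec:noise} we bound the random potential $P$ and prove Proposition \ref{pr:noise}. Theorems \ref{thm:main} and \ref{thm:auto} are proved in Section \ref{sec:dynamics}. The appendices contain the proofs of the counting and dispersive estimates.

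\section{Preliminaries}\label{sec:prelim}

\subsection{Function spaces}

Let $X^{a,c}$ be the space-time $L^2$ space with Fourier weight $\jb k^a\jb{|\tau|-\Lambda_k}^c$, on frequencies $|k|\le N$. We use
\[
\cX=X^{\frac12,b},\quad\cN=X^{-\frac12,b-1},\qquad\cX_*=X^{s,b},\quad\cN_*=X^{s-\alpha,b-1}.
\]
On an interval $I\subset[0,T]$, the spaces $\cX,\cX_*$ carry the restriction norms, and the $\cN$ or $\cN_*$ norm of $f$ is that of $\one_I\Pi_Nf$. Starred and unstarred norms differ by at most a factor $N^{O(\eta)}$.

We recall some standard facts \cite[Section 2.6]{Tao}. We have $X^{a,b}\subset C_tH^a$, and multiplication by $\one_I$ is bounded on $X^{a,b-1}$. The operator $\cI$ and its transpose map $X^{a-\alpha,b-1}$ boundedly to $X^{a,b}$. Splitting at modulation $N^{30}$ gives, for $a\le0$,
\begin{equation}\label{eq:interp}
\|f\|_{X^{a,b-1}}\lesssim N^{60\eta^2}\|f\|_{X^{a,-b}}+N^{-10}\|f\|_{L^2_{t,x}} .
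\end{equation}
The last term will always be harmless. Hence $\cN$ norms can be estimated by duality with $\cX$.

Every $u\in X^{0,b}$ is a superposition $\sum_\pm\int e^{it(\tau\pm\Lambda)}u_{\pm,\tau}\,d\tau$ with $\sum_\pm\int\jb\tau^{2b}\|u_{\pm,\tau}\|_{L^2}^2d\tau\lesssim\|u\|_{X^{0,b}}^2$. Since $b>\frac12$, the Cauchy--Schwarz and Minkowski inequalities transfer moment bounds for a random operator on such modulated free waves, if uniform in $\tau$, to moment bounds on $X^{0,b}$. We call this \emph{transference}.

In Appendix \ref{app:disp} we prove the Strichartz estimate
\begin{equation}\label{eq:L4}
\|u\|_{L^4_{t,x}}\lesssim\|u\|_{X^{2/5,b}},\qquad\text{so that}\qquad\|u_{>K}\|_{L^4_{t,x}}\lesssim K^{-1/10}\|u\|_\cX .
\end{equation}
Finally, for $j=0,1,2$,
\begin{equation}\label{eq:product}
\|Uv_1\cdots v_j\|_{H^{s-\alpha}}\lesssim\|U\|_{W^{-1/10,\infty}}\prod_i\|v_i\|_{H^s},\qquad\|v_1v_2v_3\|_{H^{s-\alpha}}\lesssim\prod_i\|v_i\|_{H^s}.
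\end{equation}
The first bound follows from duality and the fractional Leibniz rule, because $H^s\subset H^{\alpha-s}\subset W^{1/10,p}$ for some $p>3$. The second is Sobolev embedding, because $s>1-\frac\alpha2$. Compare \cite[Appendix A]{STX}.

\subsection{Gaussian estimates}

The stochastic objects below are polynomials of bounded degree in the Gaussians. By hypercontractivity, second moments in a Hilbert space control all moments. The derivatives of these objects in $t$ and $x$ are bounded by powers of $N$. Hence a bound $\preceq$ at fixed $(t,x)$ implies the same bound for the supremum over $(t,x)$. In particular, for $U$ with translation invariant law,
\begin{equation}\label{eq:sup}
\wh U(t,k)\preceq\delta\ \text{ for all }t,k\quad\Longrightarrow\quad\|\Pi_KU\|_{L^\infty_{t,x}}\preceq K\delta .
\end{equation}

Let $D$ be the derivative with respect to the Gaussians in a unit direction. Bounds on $DU$ always refer to the supremum over directions. The Gaussian Poincar\'e inequality gives, for scalar $U$,
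\begin{equation}\label{eq:poincare}
DU\preceq\delta\quad\Longrightarrow\quad U^\circ\preceq\delta .
\end{equation}
Note that $Dz$ is a free wave with $\|Dz\|_{L^\infty_tL^2_x}\lesssim N^{-1}$. Therefore
\begin{equation}\label{eq:DP}
\|DP\|_{L^\infty_tL_x^2}\preceq1,\qquad\|DQ\|_{L^\infty_tL^2_x}+\|DZ\|_{L^\infty_tL^2_x}\preceq N^{-1/2},\qquad\|DF\|_{L^\infty_tL^2_x}\preceq N^{-1}.
\end{equation}

We also use the random tensor estimate of \cite{DNY}, in the Wick-ordered form of \cite{Bri}. Let $(\gamma_i)$ be a standard Gaussian vector, and suppose that all indices range over sets of size $N^{O(1)}$. Then
\begin{equation}\label{eq:tensor}
\Big\|\sum_{i_1,\dots,i_n}T_{kl\,i_1\dots i_n}\gamma_{i_1}\diamond\dots\diamond\gamma_{i_n}\Big\|_{L^p(\Omega;\,\ell^2_l\to\ell^2_k)}\lesssim_{n,p,\delta}N^\delta\max_{S\subset\{1,\dots,n\}}\|T\|_{(l,i_{S^c})\to(k,i_S)}
\end{equation}
for all $\delta>0$. On the right are the operator norms of the indicated flattenings of $T$. They are invariant under unitary changes of the Gaussian coordinates, so we may use the complex coefficients of $e^{i(k\cdot x\pm t\Lambda_k)}$ in $z$.

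\subsection{Counting estimates}

Let $r_0$ be the distance from $\operatorname{supp}\rho$ to $0$, and let $\cB=\Z^2\cap N\operatorname{supp}\rho$. We divide $\{|k|\le r_0N/4\}$ into dyadic blocks $\jb k\sim K$, and we call $\{r_0N/4<|k|\le N\}$ the block $K=N$. For a tuple of frequencies with fixed signs, the \emph{momentum} is their sum, and the \emph{energy} is the signed sum of the corresponding values of $\Lambda$.

\begin{lem}\label{lem:count}
Count tuples with momentum $p$ and energy in a given unit interval, where $k$ lies in the block $K$ and $k_i\in\cB$.
\begin{enumerate}
\item[(i)] There are $\lesssim K^{1+\beta}\log N$ pairs $(k,k_1)$, unless $K=N$ and the signs are opposite. In that case there are $\lesssim N^{2+\beta}\jb p^{-1}$.
\item[(ii)] For $j\ge2$ there are $\lesssim N^{2j-2}K^{1+\beta}\log N$ tuples $(k,k_1,\dots,k_j)$.
\end{enumerate}
Moreover, if $k_1,k_2\in N\operatorname{supp}\rho$ and $|k|\le N$, then for constants $c',C'>0$,
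\begin{equation}\label{eq:nonres}
|\Lambda_k\pm\Lambda_{k_1}\pm\Lambda_{k_2}|\ge c'\Lambda_k-C'\jb{k+k_1+k_2}.
\end{equation}
\end{lem}

\begin{proof}
See Appendix \ref{app:count}.
\end{proof}

A time integral of $e^{it(\Omega-\tau)}$ over a subinterval of $[0,T]$ is $O(\jb{\Omega-\tau}^{-1})$, and the energies $\Omega$ occupy $O(N)$ unit intervals. Summing over these intervals thus costs at most $\log N$. We use this without further comment.

\begin{lem}\label{lem:H}
For $n\ge1$, the following hold.
\begin{enumerate}
\item[(i)] $\wh{H_n}(t,k)\preceq N^{-1}$.
\item[(ii)] $\jb{H_2,e_{\tau,k}}\preceq N^{-1}\jb k^{-1/2}$, and $\|\jb{H_n,e_{\tau,k}}\|_{L^2(\Omega)}\lesssim N^{-1-\frac\alpha2}\log N$ for $n\ge3$.
\item[(iii)] $\|H_ne_{\tau,k}\|_\cN\preceq N^{-1/2}\jb k^{-1/2}$, and $\|H_ne_{\tau,k}\|_\cN\preceq N^{-1}$ for $n\ge2$.
\item[(iv)] $\E\|\Pi_M(H_2e_{\tau,k})\|^2_{\cN_*}\lesssim N^{-2+O(\eta^2)}M^{5\eta}$.
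\end{enumerate}
\end{lem}

\begin{proof}
$H_n$ is a sum of Wick monomials, indexed by signed tuples in $\cB^n$, with coefficients $O(N^{-n})$. Each second moment is therefore bounded by $N^{-2n}$ times a count. For (i) only the momentum is fixed, and (ii) is Lemma \ref{lem:count} with $K=N$. For (iii) and (iv), apply \eqref{eq:interp} and fix the modulation of the output. The output frequency then joins the tuple. Its block $K$ has weight $K^{-1}$ in (iii) and $K^{2(s-\alpha)}$ in (iv), and $2(s-\alpha)+1+\beta\le5\eta$.
\end{proof}

By (ii) and \eqref{eq:interp},
\begin{equation}\label{eq:X}
\E\|\wh X(\cdot,k)e_k\|_{X^{0,b}}^2\lesssim N^{O(\eta^2)}\jb k^{-2\alpha},\qquad\|X\|_{L^\infty_{t,x}}\preceq1,\qquad\|X\|_\cX\preceq N^{1/2}.
\end{equation}

Let $C_N(t,x)=\E[z(t,x)z(0,0)]=\sum_k\nu(k)\cos(t\Lambda_k)e_k$, where $\nu(k)=(2\pi N)^{-2}\rho(k/N)^2$. In Appendix \ref{app:disp} we check that for $|t|\lesssim1$,
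\begin{equation}\label{eq:decay}
\|C_N(t)\|_{L^\infty}\lesssim\jb{N^\alpha t}^{-1},\qquad\|C_N(t)\|_{L^2}\lesssim N^{-1},\qquad\||x|C_N(t)\|_{L^2}\lesssim N^{-2}\jb{N^\alpha t},
\end{equation}
and that for $n\ge5$,
\begin{equation}\label{eq:mass}
N^{2+\alpha}\int_{-T}^T\int_{\T^2}C_N^n\,dx\,dt=\int_{\R\times\R^2}C^n+O(N^{-1/2}).
\end{equation}

\section{Convergence of the noise}\label{sec:noise}

\subsection{The random potential}

We first isolate the part of $P$ that is not small between high frequencies.

\begin{lem}\label{lem:P}
Let $1\le J\le M$, and write $Pu=P_Ju+6\lambda Z\Pi_J(Zu)$. Then
\begin{enumerate}
\item[(i)] $\|Pu\|_\cN\preceq\|u\|_\cX$;
\item[(ii)] $\|(P_Ju_{>J})_{>J}\|_\cN\preceq J^{-1/2}\|u\|_\cX$;
\item[(iii)] the norm of $\Pi_MP\Pi_M:\cX_*\to\cN_*$ tends to $0$ in probability.
\end{enumerate}
\end{lem}

\begin{proof}
The field $P$ is the sum of $3\lambda A^{-2}H_2$ and of terms $H_n$, $n\ge4$, with coefficients $\preceq N$. By transference, we test $H_n$ against two modulated free waves with unit $L^2$ norm. Let their frequencies $k$ and $l$ lie in the blocks $K$ and $K'$.

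We apply \eqref{eq:tensor}. By Schur's test, a flattening with $|S|=j$ has norm $\lesssim N^{-n}(\#_1\#_2)^{1/2}\log N$. Here $\#_1$ is the largest count of tuples $(k,k_1,\dots,k_j)$ with prescribed momentum and energy, and $\#_2$ is the same for $(l,k_{j+1},\dots,k_n)$. Trivially $\#_1\lesssim N^{2j}$ and $\#_2\lesssim N^{2(n-j)}$. Lemma \ref{lem:count} improves one of the two, and gives the bound
\begin{equation}\label{eq:block}
N^{-1+O(\eta^2)}\max(K,K')^{\frac{1+\beta}2},
\end{equation}
except when $n=2$, $j=1$ and $K=K'=N$. In that case the trivial bound is $O(1)$. Multiplying by the coefficient of $H_n$ and by the weight $(KK')^{-1/2}$, we obtain $\preceq\min(K,K')^{-1/2}$ in general and $\preceq1$ in the exceptional case. This proves (i).

The operator $z\Pi_Jz$ lives in the exceptional block. Its expectation is a multiplier of size $J^2N^{-2}$. The tensor of $H_2-2(z\Pi_Jz)^\circ$ is that of $H_2$ multiplied by
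\[
1-\one_{|l+k_1|\le J}-\one_{|l+k_2|\le J}=\one_{|l+k_1|,|l+k_2|>J}-\one_{|l+k_1|,|l+k_2|\le J}.
\]
Consider the flattenings with $j=1$. For the first indicator both pairs have momentum larger than $J$, so $\#_1,\#_2\preceq N^2/J$. For the second, every row and column has $O(J^2)$ non-zero entries. These flattenings are therefore $\preceq J^{-1}$, which proves (ii).

For (iii), let $K,K'\le M$. Since $A^{-2}\le N^{1-\eta/3}$, the bound \eqref{eq:block} with the weight $K^{s-\alpha}K'^{-s}$ shows that $H_2$ contributes
\[
N^{-\eta/3+O(\eta^2)}M^{5\eta/2}=N^{-\eta/3+\eta/8+O(\eta^2)}\longrightarrow0 .
\]
For $n\ge4$ we sum over $k$ and $l$ trivially. If $0<j<n$, the momentum constraints give $\preceq M^2N^{-2}$. If $j\in\{0,n\}$, Lemma \ref{lem:count}(ii) applied to $(k_1,\dots,k_n)$ gives $\preceq MN^{-3/2}$. Both are negligible after multiplication by $N$.
\end{proof}

Since $DX=-\cI(P\,DZ)$ and $\|DZ\|_\cX\preceq1$, part (i) gives
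\begin{equation}\label{eq:DX}
\|DX\|_\cX\preceq1 .
\end{equation}

\subsection{Asymptotic Gaussianity}

In the rest of this section $R=N^{1/100}$, and $X^{(n)}$ is the contribution of $H_n$ to $X$.

\begin{lem}\label{lem:CLT}
For fixed $p$, uniformly in $t_i\le T$ and $|k_i|\le R$,
\[
\E\prod_{i=1}^p\wh X(t_i,k_i)=\E\prod_{i=1}^p\wh\Psi(t_i,k_i)+O(N^{-1/3}).
\]
\end{lem}

\begin{proof}
The coefficient $\wh X(t,k)$ is the integral of $\wh{\xi_N}(t',k)$ against $\one_{[0,t]}(t')\sin((t-t')\Lambda_k)/\Lambda_k$. This function of $t'$ has supremum and total variation $O(1)$. For $n=3$ and $|k|\le R$, all energies are $\gtrsim N^\alpha$ by \eqref{eq:nonres}. Hence
\begin{equation}\label{eq:X3}
\E|\wh{X^{(3)}}(t,k)|^2\lesssim N^{2+\alpha}N^{-2}N^{-2\alpha}=N^{-\alpha}.
\end{equation}
For $n\ge5$, \eqref{eq:decay} shows that $N^{2+\alpha}C_N^n$ is bounded in $L^1_{t,x}$ and has first absolute moment $O(N^{-\alpha})$. Its integral is given by \eqref{eq:mass}. Also $\Lambda_k=(1+|k|^{2\alpha})^{1/2}+O(R^3N^{-2})$. This proves the case $p=2$, with $\Gamma$ as in \eqref{eq:Gamma}.

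For general $p$ we use the diagram formula. The chaos kernel of $\wh{X^{(n)}}(t,k)$ has Hilbert--Schmidt norm $O(1)$. Its entries are $O(N^{1+\alpha/2-n})$ and are supported on tuples with momentum $k$. By Schur's test, each flattening into two non-empty groups has norm $O(N^{-1/2})$. The diagrams whose components all have two vertices give Wick's formula. Any other diagram has two adjacent vertices whose common edges do not exhaust the legs of one of them. Contracting these two gives a kernel of Hilbert--Schmidt norm $O(N^{-1/2})$. By Cauchy--Schwarz, the whole diagram is then $O(N^{-1/2})$.
\end{proof}

\subsection{Proof of Proposition \ref{pr:noise}}

Write $X_{\le K}^{\diamond j}=H_j(X_{\le K};\E X_{\le K}^2)$. By hypercontractivity, translation invariance and Sobolev embedding, the $L^2_tW^{-1/10,\infty}$ norm of each field $U$ below is controlled by $\sup_t\E\|U(t)\|_{H^{-1/20}}^2$.

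\smallskip\noindent\emph{Step 1: removing the high frequencies.}
Put $\XX_0=F$ and $\Delta_j=\XX_j-\lambda X_{\le R}^{\diamond j}$. These differences are centred, by definition or by parity, and
\[
D\Delta_j=(DF)X^j+j\Delta_{j-1}DX_{\le R}+j\XX_{j-1}DX_{>R}.
\]
If $U$ has all Fourier coefficients $\preceq\delta$ and $\|U\|_{L^2}\preceq1$, splitting at frequency $1/\delta$ gives
\begin{equation}\label{eq:split}
\|Ue_k\|_{H^{-a}}\preceq\delta^a,\qquad0<a<1 .
\end{equation}
Suppose that $\wh{\Delta_{j-1}}(t,k)\preceq\delta$ for all $k$. Then \eqref{eq:poincare}, \eqref{eq:DP}, \eqref{eq:DX} and \eqref{eq:split} give
\[
\wh{\Delta_j}(t,k)\preceq N^{-1}+\delta^{1/2}+R^{-1/2}.
\]
For $\Delta_0$ we may take $\delta=N^{-1}$. Thus $\wh{\Delta_j}(t,k)\preceq R^{-1/8}$ for $j\le3$, and $\Delta_j$ is negligible in $H^{-1/20}$ by \eqref{eq:split}. The same argument with $F$ and $\lambda$ replaced by $1$ applies to $(X^2)^\circ-X_{\le R}^{\diamond2}$.

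\smallskip\noindent\emph{Step 2: reduction to finitely many modes.}
Fix $K$. The quantity $\E\|X_{\le R}^{\diamond j}(t)-X_{\le K}^{\diamond j}(t)\|_{H^{-1/20}}^2$ is a sum of $O(R^{12})$ products of moments. By Lemma \ref{lem:CLT}, it equals the same quantity for $\Psi$ up to $o(1)$. Since $\E|\wh\Psi(t,k)|^2\lesssim\jb k^{-2\alpha}$ and $3\beta<\frac1{20}$, the Gaussian quantity tends to $0$ as $K\to\infty$, uniformly in $t\le T$ and $R\ge K$.

\smallskip\noindent\emph{Step 3: tightness.}
For $n\ge5$, the $L^1$ bound on $N^{2+\alpha}C_N^n$ shows that the increments of
\[
t\longmapsto N^{1+\frac\alpha2}\int_0^te^{\pm it'\Lambda_k}\wh{H_n}(t',k)\,dt'
\]
over $[t_1,t_2]$ have variance $\lesssim|t_1-t_2|$. By Kolmogorov's criterion, each mode of $X^{(n)}$ is tight in $C([0,T])$, and $\E\sup_t|\wh{X^{(n)}}(t,k)|^2\lesssim\jb k^{-2\alpha}$. The field $X^{(3)}$ is negligible in $C_tH^{-1/4}$, by \eqref{eq:X3} for $|k|\le R$ and by \eqref{eq:X} for $|k|>R$. Lemma \ref{lem:CLT} now gives $X\to\Psi$ in law in $C_tH^{-1/4}$. For fixed $K$ this implies the joint convergence of the $X_{\le K}^{\diamond j}$, and Steps 1 and 2 complete the proof. \qed

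\section{The wave dynamics}\label{sec:wave_convergence}

\subsection{Contractions across the propagator}

Let $G(t,x)$ be the kernel with symbol $\sin(t\Lambda_l)/\Lambda_l$, restricted either to $|l|\le N$ or to $R<|l|\le N$ for some $R\le N^{1/2}$. For $R=M$ we call it $G^\perp$. Note that $\|G(t)\|_{L^2}\preceq1$. Put
\[
\cK_j=GC_N^j,\qquad\Sigma(t,x)=\one_{t\ge0}\,G^\perp(t,x)\,\E[P(t,x)P(0,0)].
\]

\begin{lem}\label{lem:K}
\begin{enumerate}
\item[(i)] For $j\ge1$ and $t\le T$,
\[
\int_0^te^{-i\tau t'}\wh{\cK_j}(t',k)\,dt'\preceq N^{-2},\qquad\|\wh{\cK_j}(\cdot,k)\|_{L^2(0,T)}\preceq N^{-3/2}.
\]
\item[(ii)] There is a real constant $c_N\preceq1$ with the following property. Let $\chi\in C_c^\infty(\R)$ equal $1$ near $0$. Then the symbol of space-time convolution with $\chi\Sigma$ is $\preceq1$, and it differs from $c_N$ by $\preceq M^{-1/2}$ when $|\tau|+|k|\le M^{1/2}$.
\end{enumerate}
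\end{lem}

\begin{proof}
(i) Multiplication by $C_N$ convolves a symbol with a measure of bounded mass. So for the first bound we may take $j=1$, where
\[
\wh{\cK_1}(t,k)=\frac12\sum_\pm\sum_l\frac{\nu(k-l)}{\Lambda_l}\sin\big(t(\Lambda_l\pm\Lambda_{k-l})\big).
\]
By Lemma \ref{lem:count}(i), the block $K$ contributes $\preceq N^{-2}K^{-1}K$. The only exception is the sign $-$ with $|k|\le r_0N/4$. In this case the restriction on $l$ is void, and all $l$ that occur lie in the block $N$. The sine is odd under $l\mapsto k-l$, so we may replace its coefficient by
\[
\frac12\Big(\frac{\nu(k-l)}{\Lambda_l}-\frac{\nu(l)}{\Lambda_{k-l}}\Big)=O\big(N^{-3-\alpha}|k|\big).
\]
Against the count $N^{2+\beta}\jb k^{-1}$ this again gives $\preceq N^{-2}$.

For the second bound, $\wh{\cK_j}(\cdot,k)$ is a sum of exponentials whose coefficients have total mass $\preceq N^{-1}$. Expand one factor of $|\wh{\cK_j}|^2$ in this way and apply the first bound.

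(ii) $\Sigma$ is a sum of terms $\one_{t\ge0}\cK_j$, with $j=2$ or $j\ge4$ and with coefficients $\preceq N^2$. The bound $\preceq1$ follows from (i). For $j\ge4$, \eqref{eq:decay} and Cauchy--Schwarz give
\[
N^2\iint_{0\le t\lesssim1}(t+|x|)|\cK_j|\preceq N^{-1}.
\]
So in the stated range the symbol of this term is constant, and independent of $\chi$, up to $\preceq M^{1/2}N^{-1}$.

For $j=2$ the symbol is a combination of the sums
\[
\sum_{M<|l|\le N}\sum_{k_1}\frac{\nu(k_1)\nu(k-l-k_1)}{\Lambda_l}\int_0^\infty\chi(t)e^{it(\Omega-\tau)}dt,\qquad\Omega=\pm\Lambda_l\pm\Lambda_{k_1}\pm\Lambda_{k-l-k_1}.
\]
Here $|\Omega-\tau|\gtrsim\Lambda_l$ by \eqref{eq:nonres}, so the integral equals $i(\Omega-\tau)^{-1}+O(\Lambda_l^{-2})$. The error terms add up to $\preceq N^{-2}M^{-1}$. The main terms do not depend on $\chi$. Their sum is a smooth function of the real variables $(\tau,k)$, with gradient $\preceq N^{-2}M^{-1}$. We take for $c_N$ the value of the full symbol at $(0,0)$ for one fixed $\chi$.
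\end{proof}

\subsection{Products with the first iterate}

\begin{lem}\label{lem:HX}
Let $X'$ be $X$ or $X_{>R}$ with $R\le N^{1/2}$. In the first case put $R=0$.
\begin{enumerate}
\item[(i)] $\wh{(QX')^\circ}(t,k)\preceq N^{-1/2}$ and $\E[QX']\preceq1$.
\item[(ii)] $\|(QX')^\circ e_{\tau,k}\|_\cN\preceq(R+\jb k)^{-1/2}$ for $|k|\le N$.
\item[(iii)] $\|H_qXe_{\tau,0}\|_\cN\preceq N^{-1}$ for even $q\ge2$. Moreover, $\Pi_M(PX)\to0$ in $\cN_*$ in probability.
\item[(iv)] $\|QX^2\|_\cN\preceq1$, and $\Pi_M(QX^2-2\E[QX]X)$ is negligible in $\cN$.
\end{enumerate}
\end{lem}

\begin{proof}
By the product formula, $H_qX'$ is a combination of the terms
\[
N^{1+\frac\alpha2}\,H_{q-j}\diamond\int_0^t\cK_j(t')*H_{n-j}(t-t')\,dt',\qquad0\le j\le\min(q,n).
\]
Symmetrisation decreases the norm of a chaos kernel. So to bound second moments we may replace the Wick product by an ordinary product, in which $H_{q-j}$ is built from an independent copy of $z$.

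Let $j\ge1$. The modes of $H_{n-j}$ are stationary in time, so by Lemma \ref{lem:K}(i) the time integral multiplies their $L^2(\Omega)$ norms by $\preceq N^{-2}$. If $j=q=n$, the term is a part of the mean and is $\preceq N^{-1/2}$. Otherwise all its Fourier coefficients are $\preceq N^{-3/2}$, by Lemma \ref{lem:H}(i). Its product with a plane wave is then $\preceq N^{-1}$ in $\cN$, and $\preceq M^{1/2}N^{-3/2}$ after projection by $\Pi_M$. These bounds suffice for (i)--(iii).

It remains to treat $j=0$, that is, $H_qX'$ with independent factors. Part (i) follows from Lemma \ref{lem:H}(i) and \eqref{eq:X}. Different modes of $X$ give orthogonal contributions, so transference and \eqref{eq:X} give
\begin{equation}\label{eq:modes}
\E\|H_qX'e_{\tau,k}\|^2\lesssim N^{O(\eta^2)}\sum_{R\le|l|\le N}\jb l^{-2\alpha}\sup_{\tau'}\E\|H_qe_{\tau',k+l}\|^2
\end{equation}
for each of the norms in question. With Lemma \ref{lem:H}(iii), this proves (ii) and the first part of (iii).

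For $\Pi_M(PX)$, the terms of \eqref{eq:modes} with $q=2$ and $|l|\le M^2$ contribute, by Lemma \ref{lem:H}(iv),
\[
A^{-4}N^{-2+O(\eta^2)}M^{5\eta+4\beta}\le N^{-\frac{2\eta}3+\frac{9\eta}{20}+O(\eta^2)}\longrightarrow0 .
\]
If $q\ge4$ or $|l|>M^2$, then by Lemma \ref{lem:H}(ii) the space-time Fourier coefficients of $\Pi_M(H_qe_{\tau',l})$ are $\preceq N^{-1}M^{-1}$. These terms contribute $\preceq N^2\cdot M\cdot N^{-2}M^{-2}$, which is negligible.

For (iv), the field $U=QX'^2-2\E[QX']X'$ is odd, hence centred, and $DU=(DQ)X'^2+2(QX')^\circ DX'$. By \eqref{eq:poincare}, \eqref{eq:DP}, \eqref{eq:DX} and (ii),
\[
\jb{U,e_{\tau,k}}\preceq(R+\jb k)^{-1/2},\qquad|k|\le N .
\]
With $R=0$ this gives $\|QX^2\|_\cN\preceq1$. With $R=M^4$ it shows that $\Pi_MU$ is negligible. In the remaining terms $\Pi_M(2QX_{>R}X_{\le R}+QX_{\le R}^2)$, only frequencies $\le3R$ of $QX_{>R}$ and of $Q$ contribute. By \eqref{eq:sup}, these terms equal $2\E[QX_{>R}]\Pi_MX$ up to $\preceq RN^{-1/2}$. For the same reason $\E[QX_{\le R}]\preceq RN^{-1/2}$. Since $R=N^{1/5}$, (iv) follows.
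\end{proof}

From now on $J$ is a parameter with $1\le J\le M^{1/12}$, and
\[
L=2J^4,\qquad X_\flat=X_{\le J^4}.
\]
The next lemma says that only frequencies below $L$ interact appreciably with frequencies above $M$.

\begin{lem}\label{lem:structure}
Let $h=\Pi^\perp h$, $v=\Pi_Mv$ and $\psi=\Pi_L\psi$.
\begin{enumerate}
\item[(i)] $\jb{Q,u_1u_2u_3}\preceq J^{-1/10}\prod\|u_i\|_\cX$, provided that two of the $u_i$ have only frequencies above $J$, or that all three have only frequencies at most $M$.
\item[(ii)] For $f\in\{Q,Z\}$, $\|\Pi_L(fh)\|_{L^\infty_tL^2_x}\preceq\|h\|_\cX$ and $\|\Pi^\perp(f\psi)\|_\cN\preceq\|\psi\|_{L^2_{t,x}}$.
\item[(iii)] Up to errors in $\cN$ that are $\preceq J^{-1/2}\|h\|_\cX$ and $\preceq J^{-1/2}\|v\|_\cX$ respectively,
\begin{align}
(P+2QX)h&=\Pi_J(Ph)+2\Pi_J\big(X_\flat\Pi_L(Qh)\big)+6\lambda Z\Pi_J(Zh),\label{eq:hilo}\\
\Pi^\perp\big((P+2QX)v\big)&=\Pi^\perp\big((P+2QX_\flat)v_{\le J}\big).\label{eq:lohi}
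\end{align}
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{eq:sup}, each $f\in\{Q,Z,(QX)^\circ\}$ satisfies $\|\Pi_Kf\|_{L^\infty}\preceq KN^{-1/2}$. Decompose all functions into blocks, and let $K$ be the highest block present. Put the function in this block in $L^2_x$, and put $f$, truncated to frequencies $\lesssim K$, in $L^\infty$. This costs $\preceq(K/N)^{1/2}$ and proves (ii). For (i), estimate the two remaining functions by \eqref{eq:L4}.

In the same way, the bilinear form $\jb{(QX)^\circ,u_1u_2}$ has norm $\preceq J^{-1/2}$ if both $u_i$ have frequencies above $J$, or if both have frequencies at most $M$. Next,
\[
(QX)^\circ-QX_\flat=(QX_{>J^4})^\circ-\E[QX_\flat].
\]
On functions with frequencies at most $J$, the first term on the right is an operator $\cX\to\cN$ of norm $\preceq J\cdot J^{-2}$, by Lemma \ref{lem:HX}(ii) and transference. The second is $\preceq J^4N^{-1/2}$. The transposed operator obeys the same bound. Finally, $\|\E[QX]h\|_\cN\preceq M^{-1}\|h\|_\cX$. These bounds and Lemma \ref{lem:P}(ii) give (iii).
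\end{proof}

\subsection{From low frequencies to high frequencies and back}

\begin{lem}\label{lem:return}
Let $|k|,|l|\le L$.
\begin{enumerate}
\item[(i)] Let $f,f'\in\{P,Q,Z\}$, not both equal to $P$. The kernel
\[
\mathcal T_{kl}(t,t')=\int_{\T^2}e_k\,f(t)\,G^\perp(t-t')*\big(f'(t')e_l\big)\,dx
\]
is $\preceq N^{-1/2}$ in $L^2_{t'}(0,T)$, for each $t$. Hence $\Pi_Lf\cI^\perp f'\Pi_L$ and its transpose have norm $\preceq L^2N^{-1/2}$ on $L^2_{t,x}$.
\item[(ii)] We have $\|\Pi_L(P\cI^\perp(Pe_{\tau,k}))-c_Ne_{\tau,k}\|_\cN\preceq L^{1/2}M^{-1/2}+M^{-1/8}\lesssim M^{-1/8}$, and the same holds with the transpose of $\cI^\perp$. Hence $\Pi_L(P\cI^\perp P-c_N)\Pi_L:\cX\to\cN$ has norm $\preceq LM^{-1/8}$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) By Lemma \ref{lem:H}(i), $\|G^\perp*(fe_l)\|_{L^2_x}$ is $\preceq1$ for $f=P$, and $\preceq N^{-1/2}$ for $f=Q,Z$. With \eqref{eq:DP}, this gives $D\mathcal T_{kl}\preceq N^{-1/2}$, and so $\mathcal T_{kl}^\circ\preceq N^{-1/2}$. If one of the fields is $P$, the mean vanishes by parity. Otherwise it is a sum of terms $\wh{\cK_j}$ with coefficients $\preceq N$, and Lemma \ref{lem:K}(i) applies. The operator bound is the Hilbert--Schmidt bound.

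(ii) By Lemma \ref{lem:H}(iii), $\|\cI^\perp(Pe_{\tau,k})\|_\cX\preceq1$, so its $L^2$ norm is $\preceq M^{-1/2}$. The same holds for the transpose. By \eqref{eq:poincare} and \eqref{eq:DP},
\[
\jb{Pe_{\tau',l},\cI^\perp(Pe_{\tau,k})}^\circ\preceq M^{-1/2}.
\]
Summing over $|l|\le L$ gives the first term. On $[0,T]$, the mean of $P\cI^\perp P$ is convolution with $\chi\Sigma$ for a suitable $\chi$. Where $|\tau'|+|k|>M^{1/2}$, the weight of $\cN$ at $(\tau',k)$ is $\lesssim M^{-1/8}$. So by Lemma \ref{lem:K}(ii), this convolution differs from $c_N$ by an operator $L^2_{t,x}\to\cN$ of norm $\preceq M^{-1/8}$. The last claim follows by transference.
\end{proof}

We need the analogous statement for the second iterate
\[
Y=\cI^\perp S,\qquad S=PX+QX^2 .
\]
By Lemma \ref{lem:HX}, $\|Y\|_\cX\preceq1$. Consequently $\|Y\|_{L^\infty_{t,x}}$, $\E[QY]$ and $\E[ZY]$ are all $\preceq1$.

\begin{lem}\label{lem:Y}
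For $|k|\le M^{1/12}$ and $f\in\{Q,Z\}$,
\[
\jb{PY-c_NX,e_{\tau,k}}\preceq M^{-1/24},\qquad\wh{(fY)^\circ}(t,k)\preceq M^{-1/24}.
\]
\end{lem}

\begin{proof}
In this proof $J=M^{1/12}$. Both quantities are centred, the first by parity, so it suffices to bound their derivatives. We have
\[
DS=(DP)X+(DQ)X^2+(P+2QX)DX .
\]
Let $W$ be the transpose of $\cI^\perp$ applied to $Pe_{\tau,k}$. Then $\|W\|_\cX\preceq1$, and the derivative of the first quantity is
\[
\jb{(DP)Y,e_{\tau,k}}+\jb{(DP)X+(DQ)X^2,W}+\jb{(P+2QX)W-c_Ne_{\tau,k},DX}.
\]
The first two terms are $\preceq M^{-1/2}$, because $Y$ and $W$ have frequencies above $M$. For the third we use \eqref{eq:DX} and \eqref{eq:hilo} with $h=W$. Lemma \ref{lem:return}(ii) bounds $\Pi_J(PW)-c_Ne_{\tau,k}$, and Lemma \ref{lem:return}(i) bounds $\Pi_L(QW)$ and $\Pi_L(ZW)$. The result is
\[
\preceq J^{-1/2}+M^{-1/8}+L^2N^{-1/2}\lesssim M^{-1/24}.
\]

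For the second quantity, work on $[0,t]$ with the free wave $W(t')=G^\perp(t-t')*(f(t)e_{-k})$. By Lemma \ref{lem:H}(i), $\|W\|_\cX\preceq1$. The derivative has three terms as before, with $Df$ in the first and without the term $c_Ne_{\tau,k}$. The low Fourier coefficients of $PW$, $QW$ and $ZW$ are kernels of the form in Lemma \ref{lem:return}(i). So \eqref{eq:hilo} gives $\|(P+2QX)W\|_\cN\preceq J^{-1/2}+LN^{-1/2}$, as required.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

We define
\begin{equation}\label{eq:mN}
m_N(t)=2\E[QX]-2\E[QY]+3\E[FX^2]-c_N .
\end{equation}
This is a smooth function of $t$ alone. It does not depend on $T$, and it is $\preceq1$. By Skorokhod's theorem, we may assume that the convergence in Proposition \ref{pr:noise} holds almost surely for every $T$, on a space that also carries the initial data for each $N$. We now fix
\[
J=M^{1/200},\qquad\eps=J^{-1/10}.
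\]

Write $u_N=Z+w$, $w=X+r$, $v=\Pi_Mr$, $h=\Pi^\perp r$ and $\varphi=v_{\le J}$. Then $r$ has zero data, and
\begin{equation}\label{eq:r}
\cL r+\Pi_N\big(S+(P+2QX)r+Qr^2+Fw^3+\mathcal R-m(Z+w)\big)=0,
\end{equation}
where $\mathcal R=N^\kappa\sum_{j\ge4}A^{j-3}V_N^{(j+1)}(z)w^j/j!$. If $|Aw|\le1$, then
\begin{equation}\label{eq:R}
|\mathcal R|\preceq|Aw|\,|w|^3,
\end{equation}
whatever the degree of $V_N$.

Let $B$ be a large constant, and suppose that on some interval $[0,T_1]\subset[0,T]$,
\begin{equation}\label{eq:boot}
\|v\|_{\cX_*}\le B,\qquad\|h\|_\cX\le\eps^{-1/4},\qquad\|Aw\|_{L^\infty_{t,x}}\le1 .
\end{equation}
All estimates below are on $[0,T_1]$ and are uniform in $T_1$. By \eqref{eq:L4}, $\|h\|_{L^4}\lesssim\eps$ and $\|w\|_{L^4}\preceq1$. In Steps 1--3, the only property of $m$ that we use is $\|m\|_{L^\infty_t}\preceq\eps^{-1/4}$.

\smallskip\noindent\emph{Step 1: the high frequencies.}
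Apply $\Pi^\perp$ to \eqref{eq:r}. The term $(P+2QX)r$ is described by \eqref{eq:hilo} and \eqref{eq:lohi}. By Lemma \ref{lem:structure}(i), $\Pi^\perp(Qr^2)$ equals $\Pi^\perp(Q\varphi^2)$ up to $\preceq\eps^{1/2}$. The term $\Pi^\perp(Fw^3+\mathcal R)$ is $\preceq M^{-1/10}$ in $\cN$, by \eqref{eq:R} and by \eqref{eq:L4} applied to the test function. Finally, $\|m\Pi^\perp w\|_\cN\preceq\eps^{-1/4}M^{-1/2}$. Therefore
\begin{equation}\label{eq:h}
h=-Y-\cI^\perp\big(P\varphi+Q\psi_1+Z\psi_2\big)+h',\qquad\|h'\|_\cX\preceq\eps^{1/2},
\end{equation}
where
\[
\psi_1=2X_\flat\varphi+\varphi^2,\qquad\psi_2=6\lambda\Pi_J(Zh)-m .
\]
Both $\psi_i$ have frequencies at most $L$. Moreover $\|\psi_1\|_{L^2}\preceq1$ and $\|\psi_2\|_{L^2}\preceq\eps^{-1/4}$.

\smallskip\noindent\emph{Step 2: their action on the low frequencies.}
Insert \eqref{eq:h} into $\Pi_J(Ph)$, $\Pi_L(Qh)$ and $\Pi_L(Zh)$. Use Lemma \ref{lem:Y} for $Y$, Lemma \ref{lem:return} for the middle terms, and Lemmas \ref{lem:P}(i) and \ref{lem:structure}(ii) for $h'$. Since $L=2M^{1/50}$, we get, with errors $\preceq\eps^{1/2}$,
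\begin{equation}\label{eq:read}
\begin{aligned}
\Pi_J(Ph)&=-c_N\Pi_Jw&&\text{in }\cN,\\
\Pi_L(Qh)&=-\E[QY],\quad\Pi_L(Zh)=-\E[ZY]&&\text{in }L^2_{t,x}.
\end{aligned}
\end{equation}
In particular $\|\psi_2\|_{L^2}\preceq1+\|m\|_{L^2_t}$, and \eqref{eq:h} gives
\begin{equation}\label{eq:hbound}
\|h\|_\cX\preceq1+\|m\|_{L^2_t}.
\end{equation}

For $f\in\{P,Q,Z\}$ and $|l|\le L$, the field $e_{-l}\,G^\perp(t-t')*(f(t')e_l)$ has translation invariant law and is $\preceq1$ in $L^2_x$. It is therefore $\preceq1$ in $L^\infty$. Expanding $\varphi,\psi_1,\psi_2$ in Fourier series, and using Bernstein's inequality for $h'$, we find that $\|h\|_{L^\infty}\preceq L\eps^{-1/4}+N^{1/2}\eps^{1/2}$. Also $\|v\|_{L^\infty}\lesssim M^{1/2}$. Thus
\begin{equation}\label{eq:Aw}
\|Aw\|_{L^\infty_{t,x}}\preceq\eps^{1/2}.
\end{equation}

\smallskip\noindent\emph{Step 3: the equation for the low frequencies.}
Write $\approx$ for equality up to an error that tends to $0$ in $\cN_*$ in probability. Note that $\Pi_MX\approx\Pi_JX$ and $v\approx\varphi$, with negligible errors. We claim that
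\begin{align*}
\Pi_MS&\approx2\E[QX]\,\Pi_MX,\\
\Pi_M\big((P+2QX)v\big)&\approx2\E[QX]\,v,\\
\Pi_M\big((P+2QX)h\big)&\approx-c_N\Pi_Mw-2\E[QY]\,\Pi_MX,\\
\Pi_M(Qr^2)&\approx2\Pi_J\big(\varphi\,\Pi_L(Qh)\big)\approx-2\E[QY]\,v,\\
\Pi_M(Fw^3+\mathcal R)&\approx\Pi_M\big(\XX_3+3\XX_2v+3\XX_1v^2+\lambda v^3\big)+3\E[FX^2]\,\Pi_Mw .
\end{align*}
The first line is Lemma \ref{lem:HX}(iii) and (iv). The second follows from Lemma \ref{lem:P}(iii), Lemma \ref{lem:HX}(i) and \eqref{eq:sup}. The third follows from \eqref{eq:hilo} and \eqref{eq:read}, and the fourth from Lemma \ref{lem:structure}(i) and \eqref{eq:read}. In the last line, $\mathcal R$ is negligible by \eqref{eq:R} and \eqref{eq:Aw}. The terms containing $h$ are negligible because $\|h\|_{L^4}\lesssim\eps$. The term $(F-\lambda)v^3$ is negligible because $\|\Pi_{4M}(F-\lambda)\|_{L^\infty}\preceq M/N$.

The coefficients of $\Pi_MX$ and of $v$ both add up to $m_N$. Hence
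\begin{equation}\label{eq:v}
\cL v+\Pi_M\big(\XX_3+3\XX_2v+3\XX_1v^2+\lambda v^3\big)\approx(m-m_N)\,\Pi_Mw .
\end{equation}

\smallskip\noindent\emph{Step 4: closing the bootstrap.}
Now let $m=m_N$. Let $C_0$ be a bound for $\cI:L^2_tH^{s-\alpha}\to\cX_*$. Let $\Omega_B$ be the event that $T<T_*$ and that the nonlinearity of \eqref{eq:vinfty} has $L^2([0,T];H^{s-\alpha})$ norm at most $B/(4C_0)$. These events increase to $\{T<T_*\}$.

For $|k|\le M$ we have $\Lambda_k=(1+|k|^{2\alpha})^{1/2}+O(M^3N^{-2})$. So $\cI\Pi_M$ converges strongly to $\cL_\infty^{-1}$ as an operator $L^2_tH^{s-\alpha}\to C_tH^s$. Subtract the Duhamel formulas for \eqref{eq:v} and \eqref{eq:vinfty}. By \eqref{eq:product}, Proposition \ref{pr:noise}, the first bound in \eqref{eq:boot} and Gronwall's inequality,
\[
\|v-v_\infty\|_{C([0,T_1];H^s)}\le\delta_N\quad\text{on }\Omega_B,
\]
where $\delta_N$ does not depend on $T_1$ and tends to $0$ in probability. Inserting this into \eqref{eq:v} gives $\|v\|_{\cX_*}\le B/4+o(1)$.

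Together with \eqref{eq:hbound} and \eqref{eq:Aw}, this shows the following. On $\Omega_B$, outside an event whose probability tends to $0$ and which does not depend on $T_1$, each bound in \eqref{eq:boot} improves by a factor $\frac12$. Now $w$ is a smooth curve in a finite-dimensional space with zero data. The three norms are therefore continuous in $T_1$ and vanish as $T_1\to0$. It follows that \eqref{eq:boot} holds with $T_1=T$.

Finally, $u_N=Z+X+v+h$. Both $Z$ and $h$ are negligible in $C_tH^{-1}$, while $X\to\Psi$ and $v\to v_\infty$. Letting $B\to\infty$ proves the theorem. \qed

\subsection{Proof of Theorem \ref{thm:auto}}

In macroscopic variables the mass is now
\[
m=\mu_N+3\lambda\big(A^{-2}\ov{H_2}+2\,\ov{ZX}+2\,\ov{Zh}+\ov{w^2}\big).
\]
We choose $\mu_N=2\E[QX](1)-c_N$. Under \eqref{eq:boot}, Lemma \ref{lem:structure}(ii) gives $\|m\|_{L^\infty_t}\preceq\eps^{-1/4}$. Here we used $\ov{ZX}\preceq N^{-1/2}$, which holds because $\E[ZX]=0$ and the proof of Lemma \ref{lem:HX}(i) applies to $Z$. So Steps 1--3 remain valid. Then \eqref{eq:read} gives $\|m\|_{L^2_t}\preceq1$ and, up to an error negligible in $L^2_t$,
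\begin{equation}\label{eq:mdiff}
m-m_N=3\lambda\,\ov{(X^2)^\circ+2Xv+v^2}+3\lambda A^{-2}\ov{H_2}-d_N,
\end{equation}
where
\[
d_N=2\big(\E[QX]-\E[QX](1)\big)-2\E[(Q-3\lambda Z)Y]+3\E[(F-\lambda)X^2].
\]
The term $A^{-2}\ov{H_2}$ is $O(N^{-\eta/3})$ in $L^2(\Omega;L^2_t)$, and $\Pi_Mw$ is bounded in probability in $C_tH^{-1/4}$. Their product is therefore $\approx0$.

We claim that $\int_0^Te^{i\tau t}d_N\,dt\preceq N^{-1/2}$, uniformly in $\tau$. Only powers $C_N^j$ with $j\ge3$ occur in $\E[QX]$. By \eqref{eq:decay} its time derivative is $\preceq N\jb{N^\alpha t}^{-2}$, so the first term of $d_N$ is $\preceq N^{-1}$ in $L^1_t$. The field $Q-3\lambda Z$ contains only $H_n$ with $n\ge3$. By Lemma \ref{lem:H}(iii), the second term therefore contributes $\preceq N^{-1/2}\|Y\|_\cX$. By Lemma \ref{lem:HX}(iii), the third contributes $\preceq N^{-1}\|X\|_\cX$. This proves the claim. By transference and $\|\Pi_Mw\|_{X^{0,b}}\preceq1$, it follows that $d_N\Pi_Mw$ is negligible in $\cN$.

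Thus the right side of \eqref{eq:v} is $\approx3\lambda\,\ov{(X^2)^\circ+2Xv+v^2}\,(\Pi_MX+v)$. As an element of $L^2_tH^{s-\alpha}$, this expression is locally Lipschitz in $v\in C_tH^s$, in $X\in C_tH^{-1/4}$ and in $\ov{(X^2)^\circ}\in L^2_t$. Hence \eqref{eq:SNLW2} has a unique maximal solution of the form $\Psi+v_\infty$, and Step 4 applies to it without change. \qed

\appendix

\section{Proof of the counting estimates}\label{app:count}

We prove Lemma \ref{lem:count}. We may replace $\Lambda_k$ by $\Lambda^0(k)=N^\alpha\omega(|k|/N)$, which differs from it by at most $1$.

We use one elementary fact. Let a set have diameter $\lesssim R$, where $R\ge1$. Suppose that $|\nabla\Phi|\gtrsim\delta$ on this set, and that $|\nabla^2\Phi|\lesssim\delta/R$ on a neighbourhood of width comparable to $R$. Then $\Phi$ takes values in a given unit interval at $\lesssim R(1+\delta^{-1})$ lattice points of the set. To see this, cover the set by $O(1)$ squares, on each of which one partial derivative has modulus $\gtrsim\delta$, and count along lines.

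Take $\Phi(k)=\Lambda^0(k)\pm\Lambda^0(p-k)$, with $p-k\in\cB$. Since $\omega'$ is strictly decreasing, $\omega'(r)-\omega'(r_0)\gtrsim r^{-\beta}$ for $r\le r_0/4$. So in a block $K<N$ we may take $R=K$ and $\delta=K^{-\beta}$, which gives $K^{1+\beta}$.

For the block $N$, note that $\zeta\mapsto\omega'(|\zeta|)\zeta/|\zeta|$ is odd and injective. Its differential has the non-zero eigenvalues $\omega''$ and $\omega'/|\zeta|$. It is therefore bi-Lipschitz on compact annuli. For the sign $+$, this gives $|\nabla\Phi|\sim N^{-1-\beta}|2k-p|$ and $|\nabla^2\Phi|\lesssim N^{-1-\beta}$. Each dyadic shell around $p/2$ thus contributes $\lesssim N^{1+\beta}$. For the sign $-$, we get $|\nabla\Phi|\sim N^{-1-\beta}|p|$ and $|\nabla^2\Phi|\lesssim N^{-2-\beta}|p|$. Taking $R=N$ gives $N^{2+\beta}/|p|$, and the case $p=0$ is trivial. This proves (i).

For (ii), fix $k_2,\dots,k_j$, apply (i), and use $\sum_{k_2\in\cB}\jb{p'-k_2}^{-1}\lesssim N$.

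For \eqref{eq:nonres}, let $\zeta+\zeta_1+\zeta_2=0$ with $\zeta_1,\zeta_2\in\operatorname{supp}\rho$. The ratio
\[
\big|\omega(|\zeta|)\pm\omega(|\zeta_1|)\pm\omega(|\zeta_2|)\big|\,/\,\omega(|\zeta|)
\]
is continuous and positive for $\zeta\ne0$, because $\omega$ is increasing and strictly subadditive. As $\zeta\to0$, its lower limit is at least $1-\omega'(r_0)/\omega'(0+)>0$. By compactness it is bounded below. This proves \eqref{eq:nonres} when $k+k_1+k_2=0$. The general case follows from $|\Lambda^0(k)-\Lambda^0(k')|\le\Lambda^0(k-k')\lesssim\jb{k-k'}$. \qed

\section{Dispersive estimates}\label{app:disp}

\begin{proof}[Proof of \eqref{eq:L4}]
We may again replace $\Lambda$ by $\Lambda^0$. Consider the kernel on $\R^2$ of $e^{it\Lambda^0}$, smoothly localised to $|\zeta|\sim K\le N$. If $|x|\ll|t|K^{-\beta}$, integrate by parts in the radial variable. Otherwise use the decay $\jb{K|x|}^{-1/2}$ of the angular integral. In both cases the kernel is $\lesssim K^2\jb{K^\alpha t}^{-1/2}$. It decays rapidly for $|x|\gg1+|t|$, so its periodisation obeys the same bound for $|t|\le T$.

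By interpolation, the $L^{4/3}\to L^4$ norm is $\lesssim K\jb{K^\alpha t}^{-1/4}$. This has $L^2(-T,T)$ norm $\lesssim K^{1-\alpha/4}$. By Young's inequality and $TT^*$, a free wave of frequency $K$ and unit $L^2$ norm is $\lesssim K^{1/2-\alpha/8}$ in $L^4_{t,x}$. Since $\frac12-\frac\alpha8<\frac25$, summation and transference give \eqref{eq:L4}.
\end{proof}

\begin{proof}[Proof of \eqref{eq:decay} and \eqref{eq:mass}]
The two $L^2$ bounds follow from Plancherel's theorem, with finite differences in $k$ for the weight. Let $C^{(N)}$ be defined like $C$, with $\omega_N$ in place of $\omega$. By Poisson summation,
\[
C_N(t,x)=\sum_{j\in\Z^2}C^{(N)}\big(N^\alpha t,N(x+2\pi j)\big).
\]
The Hessian of $\omega_N(|\zeta|)$ is uniformly non-degenerate on $\operatorname{supp}\rho$ for large $N$. By stationary phase, $|C^{(N)}(t,x)|\lesssim\jb t^{-1}$, with rapid decay for $|x|\gg\jb t$. Since $\alpha\le1$, only $O(1)$ terms of the sum lie outside the region of rapid decay. This proves \eqref{eq:decay}.

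In \eqref{eq:mass}, pass to microscopic variables. The times $|t|>N^{1/4}$ contribute $O(N^{-1/2})$ to both sides, because the spatial integrals are $O(\jb t^{-3})$. For $|t|\le N^{1/4}$, the terms $j\ne0$ and the region outside the fundamental domain contribute $O(N^{-\infty})$, and $\|C^{(N)}(t)-C(t)\|_{L^2}\lesssim|t|N^{-2\alpha}$. This gives \eqref{eq:mass}.
\end{proof}

\end{document}
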